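\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\rel}[1]{\mathbb{#1}}
\newcommand{\AB}{(\rel A,\rel B)}
\newcommand{\ea}{\ensuremath{\{\exists,\land\}}}
\newcommand{\efa}{\ensuremath{\{\exists,\forall,\land\}}}
\newcommand{\eao}{\ensuremath{\{\exists,\land,\lor\}}}
\newcommand{\PMC}{\mathrm{PMC}}
\newcommand{\Ptime}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\ZL}{\mathbb{Z}_L}
\newcommand{\pE}{\widetilde{\mathrm{E}}}
\newcommand{\paragr}[1]{\smallskip\noindent\textbf{#1}}

\title{Fixed-Template Promise Model Checking Problems\\ of Subexponential Complexity}
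\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under the Exponential Time Hypothesis (ETH), a fixed-template constraint satisfaction problem (CSP) is either solvable in polynomial time or requires fully exponential time. Unconditionally, its width is either bounded or linear. We show that both gaps disappear for the Promise CSP, that is, for promise model checking of primitive positive sentences.

For every rational $\alpha\in(0,1/2]$ we construct a pair of finite structures whose Promise CSP is $\NP$-complete and yet solvable in time $2^{O(n^\alpha)}$, where $n$ is the number of variables. The exponent $\alpha$ is optimal under ETH. Without any assumption, the width of the template and the level of the Lasserre hierarchy needed to solve it are both $\Theta(n^\alpha)$.
\end{abstract}

\section{Introduction}

Every finite relational structure $\rel A$ defines a model checking problem: decide whether a given \ea-sentence holds in $\rel A$. This is the constraint satisfaction problem (CSP) over $\rel A$. In the \emph{Promise CSP}~\cite{AGH17,BG21,BBKO21}, two finite structures $\rel A$ and $\rel B$ are fixed, and sentences true in $\rel A$ have to be told apart from sentences false in $\rel B$. Asimi, Barto, and Butti~\cite{ABB22} place this problem in a family of \emph{promise model checking} problems, one for each fragment of first-order logic, and reduce the family to four fragments. They classify the fragment \eao\ and name the classification for \ea\ as a major open goal.

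This paper concerns the shape that such a classification can have. For the CSP, the dichotomy between $\Ptime$ and $\NP$-complete comes with two much wider gaps, which Subsection~\ref{subsec:intro-mc} recalls. Subsection~\ref{subsec:intro-pmc} asks whether these gaps survive in the promise setting, and Subsection~\ref{subsec:intro-contrib} gives the answer.

\subsection{Time and width of model checking} \label{subsec:intro-mc}

Let $n$ be the number of variables of the input sentence. By the theorem of Bulatov~\cite{Bul17} and Zhuk~\cite{Zhu20}, every finite-template CSP is in $\Ptime$ or $\NP$-complete. Jonsson, Lagerkvist, and Roy~\cite{JLR21} proved that, under the Exponential Time Hypothesis (ETH), none of the $\NP$-complete cases can be solved in time $2^{o(n)}$. So the running time is either polynomial or $2^{\Theta(n)}$.

The second gap is unconditional. The \emph{width} of a template is the number of variables that the local consistency algorithm must inspect at once in order to be correct. A CSP either has bounded width or needs a linear number of levels even in the stronger Lasserre hierarchy~\cite{BK14,TZ18}.

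The two gaps have a common cause. Hardness of CSPs is transferred by gadget reductions, and these increase the size of an instance only by a constant factor.

\subsection{Promise model checking problem} \label{subsec:intro-pmc}

Gadget reductions do not explain all hardness of Promise CSPs. Many hardness proofs start from the PCP theorem and enlarge the instance polynomially~\cite{AGH17,BBKO21,BK22}. This leaves room for $\NP$-complete templates with subexponential algorithms, but the blow-up could just as well be an artefact of the proofs.

Atserias and Dalmau~\cite{AD22} studied Promise CSPs of sublinear width. They found an algebraic necessary condition and used their method to show that approximate graph coloring with a constant number of colors does not have sublinear width. Intermediate behavior is known for related problems outside the fixed-template framework. It appears when the number of colors grows with $n$~\cite{AD22,GJ24}, and for approximation problems such as Unique Games~\cite{ABS15}. To our knowledge, no fixed finite template was known to have unbounded but sublinear width, or to be $\NP$-complete and solvable in time $2^{o(n)}$.

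\begin{example} \label{ex:two}
Fix a system of Boolean constraints and consider the following game. Each of two players wears a hat showing one constraint and sees only the other player's hat. Each player then announces an assignment to all the variables. The team wins if at least one announcement satisfies the constraint on the announcer's own hat.

If the system is satisfiable, the team can always win. If every assignment satisfies fewer than half of the constraints, then on a random pair of hats each player succeeds with probability below $1/2$, so the team loses on some pair. By the PCP theorem, these two cases are $\NP$-hard to distinguish.

Suppose now that the team has to win only on a given set of $n$ pairs of hats. Make the first player responsible for a pair if the hat that she sees in it appears on her partner in at most $\sqrt n$ pairs. At most $\sqrt n$ of her partner's hats occur in the remaining pairs, and we make him responsible for those pairs. Whatever a player sees, there are now at most $\sqrt n$ constraints to satisfy. Exhaustive search therefore either refutes the system or finds a winning strategy, in time $2^{O(\sqrt n)}$.
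\end{example}

\subsection{Contributions} \label{subsec:intro-contrib}

Our main result, Theorem~\ref{thm:main}, provides for every rational $\alpha\in(0,1/2]$ a finite template whose Promise CSP is $\NP$-complete, is solvable in time $2^{O(n^\alpha)}$, and has width $\Theta(n^\alpha)$. The Lasserre level is $\Theta(n^\alpha)$ as well, and under ETH the exponent in the running time cannot be lowered. Figure~\ref{fig:result} compares this with the CSP.

\begin{figure}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
\textbf{Problem} & \textbf{Time (lower bounds under ETH)} & \textbf{Width}\\
\hline\hline
tractable CSP & polynomial & $O(1)$ or $\Theta(n)$\\
\hline
$\NP$-complete CSP & $2^{\Theta(n)}$ & $\Theta(n)$\\
\hline\hline
tractable Promise CSP, Corollary~\ref{cor:affine} & polynomial & $\Theta(n^\alpha)$\\
\hline
$\NP$-complete Promise CSP, Theorem~\ref{thm:main} & $2^{n^{\alpha\pm o(1)}}$ & $\Theta(n^\alpha)$\\
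\hline
\end{tabular}
\caption{\label{fig:result} Known results (top) and new results (bottom), for rational $0<\alpha\le 1/2$.}
\end{figure}

Under ETH, the $\NP$-complete Promise CSPs thus split into infinitely many densely ordered classes. The polynomial blow-up in hardness proofs is sometimes unavoidable, and its degree cannot be bounded independently of the template (Corollary~\ref{cor:blowup}). Our templates are $\NP$-complete, so we do not refute the dichotomy between $\Ptime$ and $\NP$-complete. That question remains open.

The main step is to express games like Example~\ref{ex:two} by a fixed pair of finite structures in such a way that \emph{every} sentence, however it is built, can be read as such a game. The weak structure records only the announcements. The strong structure also records what the announcer sees. This forces the views to agree whenever a variable is reused, so an instance with many different views must be large. A suitable pattern of visibility then gives any prescribed exponent.

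Several ingredients have precedents. Hat-guessing games are surveyed in~\cite{BHKL08}, and variables that stand for tuples of variables are common in reductions between Promise CSPs~\cite{BK22}. The translation of entropy inequalities into partitions of finite sets goes back to Romashchenko, Shen, and Vereshchagin~\cite{RSV02}. The inequality that we need is close in spirit to index coding bounds for circulant graphs~\cite{BKL13}.

\section{Preliminaries}

\paragr{Structures and sentences.}
As in~\cite{ABB22}, structures are finite, have at least two elements, and have only nonempty proper relations. Our signatures are finite. We write $[k]=\{1,\dots,k\}$, and logarithms are binary.

We identify an \ea-sentence with its set $Y$ of variables together with its set of atoms, and we put $n=|Y|$. Since no atom is repeated, the length of a sentence is polynomial in $n$. The sentence is true in $\rel A$ if some map $Y\to A$ satisfies all its atoms.

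A \emph{template} is a pair $\AB$ of structures in the same signature such that there is a homomorphism $\rel A\to\rel B$. The problem \ea-$\PMC\AB$ is to accept the sentences true in $\rel A$ and to reject those false in $\rel B$. It always belongs to $\NP$.

\paragr{Boolean instances.}
A \emph{Boolean instance of arity $q$} on a set $X$ is a list of constraints $(c,Q)$, where $c\in X^q$ is the \emph{scope} and $\emptyset\subsetneq Q\subsetneq\{0,1\}^q$. Its \emph{value} is the largest fraction of constraints satisfied by a map $X\to\{0,1\}$. Apart from repetitions in the list, it is a sentence over a two-element structure, so the next two notions apply to it.

\paragr{Width.}
A \emph{$k$-strategy} for a sentence in $\rel A$ is a nonempty family $\mathcal H$ of partial maps from $Y$ to $A$, with domains of size at most $k$, such that
\begin{itemize}
\item every member satisfies all atoms whose variables lie in its domain,
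\item every restriction of a member is a member, and
\item every member with fewer than $k$ variables extends in $\mathcal H$ to any further variable.
\end{itemize}
The \emph{width} of $\AB$ maps $n$ to the least $k$ such that every $n$-variable sentence with a $k$-strategy in $\rel A$ is true in $\rel B$.

\paragr{Lasserre level.}
Let $\mathcal F_d$ be the linear span of the functions $A^Y\to\mathbb R$ that depend on at most $d$ variables. A \emph{pseudo-solution of level $d$} for a sentence in $\rel A$ is a linear map $\pE\colon\mathcal F_{2d}\to\mathbb R$ such that
\begin{enumerate}
\item[(P1)] $\pE\,1=1$,
\item[(P2)] $\pE f^2\ge0$ for all $f\in\mathcal F_d$, and
\item[(P3)] $\pE f=0$ whenever $f$ depends only on a set $S$ of at most $2d$ variables and vanishes on every assignment that satisfies all atoms with variables in $S$.
\end{enumerate}
The \emph{Lasserre level} of $\AB$ is defined like the width, with pseudo-solutions in place of strategies. Given a pseudo-solution of level $d$, consider the partial maps on at most $d$ variables whose indicator functions have positive $\pE$. They form a $d$-strategy. Hence the Lasserre level is at most the width.

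\paragr{Results used without proof.}
We use ETH in the form that satisfiability of 3-CNF formulas with $m$ clauses cannot be decided in time $2^{o(m)}$~\cite{IPZ01}. The lower bounds also rely on the following three theorems. The last one is the hitting property of walks on constant-degree expanders.

\begin{theorem}[\cite{Din07,BS08}] \label{thm:pcp}
There are $\delta\in(0,1/4]$ and a polynomial-time algorithm that turns a 3-CNF formula with $m$ clauses into a Boolean instance of arity $3$ with $m(\log m)^{O(1)}$ constraints. The instance is satisfiable if the formula is, and it has value at most $1-\delta$ otherwise.
\end{theorem}

\begin{theorem}[\cite{Gri01,Sch08}] \label{thm:xor}
For every sufficiently large $m$ there is a system of $m$ equations modulo $2$, each in three variables, that has value at most $3/4$ and has a pseudo-solution of level $\Omega(m)$.
\end{theorem}

\begin{theorem}[see~\cite{HLW06}] \label{thm:walks}
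For all $\delta,\eta>0$ there are a number $t$ and an algorithm that, given $m$, computes in time polynomial in $m$ a list of $\Theta(m)$ tuples from $[m]^t$ with the following property. For every $T\subseteq[m]$ with $|T|\le(1-\delta)m$, at most an $\eta$ fraction of the tuples lie in $T^t$.
\end{theorem}

\section{Guessing templates} \label{sec:templates}

In this section we define the templates and explain how to read a sentence as a game. Fix integers $a\ge1$, $L\ge2a$, and $q\ge1$, and put
\[
\alpha=a/L,\qquad \ell=L-2a+1\ge1 .
\]
Constants hidden in asymptotic notation may depend on $a$, $L$, and $q$.

\subsection{Definition}

There are $L$ players, indexed by $\ZL$ and seated around a table. Each sees the hats of the players at distance at least $a$. Formally, for a tuple $c=(c_j)_{j\in\ZL}$, the \emph{view} of player $j$ is the $\ell$-tuple
\[
c_{N(j)}=(c_{j+a},c_{j+a+1},\dots,c_{j+L-a}).
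\]
The case $a=1$, $L=2$ is Example~\ref{ex:two}.

\begin{definition} \label{def:template}
The \emph{guessing template} $\AB$ with parameters $a,L,q$ has universes $A=\{0,1\}^{Lq}$ and $B=\{0,1\}$. For every tuple $Q=(Q_j)_{j\in\ZL}$ of nonempty proper subsets of $\{0,1\}^q$, the signature has a symbol $R_Q$ of arity $1+Lq$. We write its arguments as $(z,(w_{j,i})_{j\in\ZL,\,i\in[q]})$.
\begin{itemize}
\item Such a tuple belongs to $R_Q^{\rel A}$ if $z$ is a concatenation $b_0b_1\cdots b_{L-1}$ of blocks $b_j\in Q_j$ and, for all $j$ and $i$, the string $w_{j,i}$ begins with the $i$-th bit of $b_j$ followed by the blocks of $b_{N(j)}$.
\item It belongs to $R_Q^{\rel B}$ if $(w_{j,1},\dots,w_{j,q})\in Q_j$ for at least one $j\in\ZL$.
\end{itemize}
\end{definition}

The prescribed beginning of $w_{j,i}$ has length $1+\ell q\le Lq$, and the remaining bits are unconstrained. All the relations are nonempty and proper. The map that takes a string to its first bit is a homomorphism $\rel A\to\rel B$, so $\AB$ is a template.

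In $\rel B$, the value of $w_{j,i}$ is the bit that player $j$ announces for the $i$-th variable on her own hat. In $\rel A$, it also carries the values of everything that she sees.

\subsection{The game behind a sentence} \label{subsec:game}

Let $\phi$ be an arbitrary sentence in this signature, with variables $Y$. A \emph{slot} is a pair $(y,p)\in Y\times[Lq]$, thought of as the $p$-th bit of $y$. In $\rel A$, an atom $R_Q(z,(w_{j,i}))$ requires each of the first $1+\ell q$ slots of each $w_{j,i}$ to equal a particular slot of $z$. We say that the atom \emph{links} these pairs of slots. Let $X$ be the set of classes of the equivalence relation generated by all links.

For an atom $R_Q(z,(w_{j,i}))$, the classes of the slots of $z$, cut into blocks of length $q$, form a tuple $c=(c_j)_{j\in\ZL}$ of scopes $c_j=(c_{j,1},\dots,c_{j,q})\in X^q$. We call $c$ the \emph{deal} of the atom. By the definition of $X$,
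\begin{equation} \label{eq:slots}
\text{the first $1+\ell q$ slots of $w_{j,i}$ have the classes $(c_{j,i},\,c_{N(j)})$.}
\end{equation}
A deal is determined by the variable $z$, so $\phi$ has at most $n$ different deals.

Let $I(\phi)$ be the Boolean instance on $X$ consisting of the constraints $(c_j,Q_j)$ of all atoms, for all $j\in\ZL$. Suppose further that a \emph{responsible player} $r(c)\in\ZL$ has been chosen for each deal $c$. For $v\in(X^q)^\ell$, let $I_v$ be the set of constraints $(c_j,Q_j)$ that come from atoms whose deal $c$ satisfies $r(c)=j$ and $c_{N(j)}=v$. Each atom contributes to exactly one $I_v$, and each $I_v$ is a part of $I(\phi)$.

\begin{lemma} \label{lem:game}
\leavevmode
\begin{enumerate}
\item If $\phi$ is true in $\rel A$, then $I(\phi)$ is satisfiable.
\item If every $I_v$ is satisfiable, then $\phi$ is true in $\rel B$.
\end{enumerate}
\end{lemma}

\begin{proof}
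A satisfying assignment $Y\to A$ gives equal bits to linked slots. It therefore induces a map $X\to\{0,1\}$, and this map satisfies $I(\phi)$ by Definition~\ref{def:template}.

For the second item, choose a solution $h_v\colon X\to\{0,1\}$ of each $I_v$, taking $h_v=0$ when $I_v$ is empty. For $y\in Y$, write the classes of its first $1+\ell q$ slots as $(x,v)$ with $x\in X$ and $v\in(X^q)^\ell$, and set $g(y)=h_v(x)$.

Consider an atom $R_Q(z,(w_{j,i}))$ with deal $c$, and let $j=r(c)$ and $v=c_{N(j)}$. By~\eqref{eq:slots}, $g(w_{j,i})=h_v(c_{j,i})$ for all $i\in[q]$. Since $(c_j,Q_j)$ belongs to $I_v$, we get $(g(w_{j,1}),\dots,g(w_{j,q}))\in Q_j$. Thus $g$ satisfies the atom in $\rel B$.
\end{proof}

\section{Upper bounds}

We now show that the responsible players can always be chosen so that every $I_v$ has only $O(n^\alpha)$ constraints.

\subsection{An entropy inequality}

We write $H$ for Shannon entropy.

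\begin{lemma} \label{lem:entropy}
Let $C=(C_j)_{j\in\ZL}$ be a tuple of random variables with finite ranges. Then
\[
\frac1L\sum_{j\in\ZL}H(C_j\mid C_{N(j)})\le\alpha\,H(C).
\]
\end{lemma}

\begin{proof}
Denote the left-hand side by $\gamma$. For $t\in[L]$, let
\[
f(t)=\frac1L\sum_{j\in\ZL}H(C_j,C_{j+1},\dots,C_{j+t-1}).
\]
For $t<L$, the difference $f(t+1)-f(t)$ is the average of $H(C_j\mid C_{j+1},\dots,C_{j+t})$ over $j$. It is nonnegative and does not increase with $t$, so $f$ is nondecreasing and concave. Also $f(1)\ge\gamma$ and $f(L)=H(C)$.

If $1\le t\le\ell$, then $C_{j+a},\dots,C_{j+a+t-1}$ all occur in $C_{N(j)}$. Hence
\[
H(C_j,C_{j+1},\dots,C_{j+a+t-1})\ge H(C_{j+a},\dots,C_{j+a+t-1})+H(C_j\mid C_{N(j)}),
\]
and averaging over $j$ gives
\begin{equation} \label{eq:step}
f(t+a)\ge f(t)+\gamma\qquad(1\le t\le\ell).
\end{equation}

Write $L-a=s+pa$ with $0\le s<a$. Then $p\ge1$ because $L\ge2a$. Concavity between $1$ and $1+a$, together with~\eqref{eq:step} for $t=1$, yields
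\[
f(1+s)\ge f(1)+\frac sa\bigl(f(1+a)-f(1)\bigr)\ge\Bigl(1+\frac sa\Bigr)\gamma .
\]
Now apply~\eqref{eq:step} with $t=1+s,\ 1+s+a,\ \dots,\ 1+s+(p-1)a$, noting that the last value equals $\ell$. We obtain
\[
H(C)\ge f(1+s+pa)\ge\Bigl(1+\frac sa+p\Bigr)\gamma=\frac La\,\gamma. \qedhere
\]
\end{proof}

\subsection{Choosing the responsible players}

\begin{lemma} \label{lem:responsible}
Let $S$ be a finite set and let $P$ be a set of at most $n$ tuples from $S^{\ZL}$. One can find in polynomial time a map $r\colon P\to\ZL$ such that, for all $j\in\ZL$ and $v\in S^\ell$,
\[
\bigl|\{c_j: c\in P,\ r(c)=j,\ c_{N(j)}=v\}\bigr|\le\frac{2}{1-2^{-\alpha}}\;n^\alpha .
\]
\end{lemma}

\begin{proof}
We may assume that $P\neq\emptyset$. For a set $U$ of tuples, let $U_j(v)$ be the number of $c\in U$ with $c_{N(j)}=v$, and let $U_j(v,x)$ be the number of those that moreover satisfy $c_j=x$. Put $K=2|P|^\alpha$. Call $c\in P$ \emph{heavy at $j$} if
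\[
P_j(c_{N(j)},c_j)\ge P_j(c_{N(j)})/K .
\]
For fixed $j$ and $v$, the tuples with $c_{N(j)}=v$ that are heavy at $j$ have at most $K$ different entries $c_j$.

We claim that at least half of the tuples are heavy at some $j$. Suppose instead that the set $U$ of tuples heavy at no $j$ has more than $|P|/2$ elements, and let $C$ be uniformly distributed on $U$. For $c\in U$ and $v=c_{N(j)}$ we have $U_j(v,c_j)\le P_j(v,c_j)<P_j(v)/K$. Therefore
\[
H(C_j\mid C_{N(j)})
=\mathrm E\log\frac{U_j(C_{N(j)})}{U_j(C_{N(j)},C_j)}
>\log K-\mathrm E\log\frac{P_j(C_{N(j)})}{U_j(C_{N(j)})}.
\]
The expectation of the last fraction is at most $\sum_vP_j(v)/|U|=|P|/|U|<2$. By Jensen's inequality, for every $j$,
\[
H(C_j\mid C_{N(j)})>\log K-1=\alpha\log|P|\ge\alpha H(C).
\]
This contradicts Lemma~\ref{lem:entropy} and proves the claim.

For each tuple $c$ that is heavy at some $j$, let $r(c)$ be such a $j$. Remove these tuples from $P$ and repeat with the rest. After $i$ rounds at most $n/2^i$ tuples remain. So, for fixed $j$ and $v$, the total number of entries collected over all rounds is at most $\sum_{i\ge0}2(n/2^i)^\alpha$, which is the stated bound.
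\end{proof}

\subsection{Time and width}

\begin{theorem} \label{thm:upper}
Let $\AB$ be the guessing template with parameters $a,L,q$.
\begin{enumerate}
\item \ea-$\PMC\AB$ is solvable in time $2^{O(n^\alpha)}$.
\item The width of $\AB$ is $O(n^\alpha)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Given $\phi$, compute $X$ and the set of deals, which has at most $n$ elements. Choose the responsible players by Lemma~\ref{lem:responsible} with $S=X^q$. There are $L$ players and at most $2^{2^q}$ constraints with a given scope. Hence every $I_v$ has $O(n^\alpha)$ constraints and involves $O(n^\alpha)$ elements of $X$.

For the first item, test every nonempty $I_v$ by exhaustive search and accept if all of them are satisfiable. At most $n$ of these instances are nonempty, so the time is $2^{O(n^\alpha)}$. By Lemma~\ref{lem:game}, a sentence true in $\rel A$ is accepted, and an accepted sentence is true in $\rel B$.

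For the second item, let $\mathcal H$ be a $k$-strategy for $\phi$ in $\rel A$, where $k=\max_v|I_v|+Lq+1=O(n^\alpha)$. By Lemma~\ref{lem:game} it suffices to show that each $I_v$ is satisfiable. For every constraint of $I_v$ choose an atom that contributes it, and let $Z$ be the set of first arguments of the chosen atoms. Then $|Z|+Lq+1\le k$. Fix $h\in\mathcal H$ with domain $Z$.

Call a bit $b$ \emph{possible} at a slot $(y,p)$ if some $h'\in\mathcal H$ extends $h$, is defined on $y$, and gives $y$ a string whose $p$-th bit is $b$. Suppose that an atom links $(y,p)$ with $(y',p')$ and that $h'$ shows $b$ to be possible at $(y,p)$. Restrict $h'$ to $Z\cup\{y\}$ and then extend it within $\mathcal H$ to all variables of the atom. This takes at most $k$ variables. The resulting map satisfies the atom, so $b$ is possible at $(y',p')$. It follows that equivalent slots have the same possible bits.

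At a slot of a variable $z\in Z$, the only possible bit is the one given by $h(z)$. Thus $h$ induces a well-defined assignment to the classes of all slots of variables in $Z$. Finally, consider a chosen atom $R_Q(z,(w_{j,i}))$. Extending $h$ to its variables shows that the $j$-th block of $h(z)$ lies in $Q_j$ for every $j$. So the induced assignment satisfies all constraints of $I_v$.
\end{proof}

The proof of Lemma~\ref{lem:game} is constructive. The algorithm therefore also solves the search problem: whenever it accepts, it finds a satisfying assignment in $\rel B$.

\section{Lower bounds}

The lower bounds come from playing the game on Boolean instances of small value.

\subsection{Instances of small value}

Let $\delta$ be the constant from Theorem~\ref{thm:pcp}.

\begin{lemma} \label{lem:amplify}
For every $L$ there are a number $q$ and a polynomial-time algorithm that turns a Boolean instance $I$ of arity $3$ with $m$ constraints into a Boolean instance $I'$ of arity $q$ with $\Theta(m)$ constraints, such that the following hold.
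\begin{enumerate}
\item If $I$ is satisfiable, then so is $I'$.
\item If $I$ has value at most $1-\delta$, then $I'$ has value at most $1/(3L)$.
\item Every pseudo-solution for $I$ is a pseudo-solution of the same level for $I'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:walks} with $\eta=1/(3L)$ and put $q=3t$. For each tuple in the list, $I'$ contains the conjunction of the corresponding $t$ constraints of $I$. Its scope is the concatenation of their scopes, and its relation is the product of their relations, which is nonempty and proper.

The first two items are immediate. For the third, note that an assignment satisfying all constraints of $I$ within a set $S$ of variables also satisfies all constraints of $I'$ within $S$. Hence (P3) for $I$ implies (P3) for $I'$.
\end{proof}

\subsection{The reduction}

\begin{proposition} \label{prop:reduction}
Let $\AB$ be the guessing template with parameters $a,L,q$. From a Boolean instance $I$ of arity $q$ with $m$ constraints one can compute in polynomial time a sentence $\phi_I$ with $O(m^{1/\alpha})$ variables, and no more atoms than variables, such that the following hold.
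\begin{enumerate}
\item If $I$ is satisfiable, then $\phi_I$ is true in $\rel A$.
\item If $I$ has value at most $1/(3L)$, then $\phi_I$ is false in $\rel B$.
\item If $I$ has a pseudo-solution of level $d$, then $\phi_I$ has a pseudo-solution of level $\lfloor d/(Lq)\rfloor$ in $\rel A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ be the set of variables that occur in $I$, so $|X|\le qm$. Put $M=\lceil m^{1/a}\rceil$. Label the elements of $[M]^a$ by constraints of $I$, using each constraint at most $\lceil M^a/m\rceil\le2M^a/m$ times.

A \emph{seed} is a tuple $s\in[M]^{\ZL}$. The \emph{window} of player $j$ is the set of positions $j,j+1,\dots,j+a-1$. Let $(c_j(s),Q_j(s))$ be the constraint that labels $(s_j,\dots,s_{j+a-1})$, and let $s_{-j}$ be the restriction of $s$ to the $L-a$ positions outside the window of $j$. The windows of the players $j+a,\dots,j+L-a$ are disjoint from the window of $j$. Therefore $s_{-j}$ determines the view $c_{N(j)}(s)$.

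The sentence $\phi_I$ has a variable $z[s]$ for every seed $s$. It also has a variable $w[j,u,x]$ for every player $j$, every $u$ of the form $s_{-j}$, and every $x\in X$. For every seed $s$ it has the atom
\begin{equation} \label{eq:atom}
R_{Q(s)}\Bigl(z[s],\ \bigl(w[j,\,s_{-j},\,c_{j,i}(s)]\bigr)_{j\in\ZL,\,i\in[q]}\Bigr).
\end{equation}
There are $M^L$ atoms. The number of variables is $M^L+LM^{L-a}|X|\le(1+Lq)M^L=O(m^{1/\alpha})$.

To an arbitrary map $h\colon X\to\{0,1\}$ we associate the following assignment $\Phi(h)$ in $A$.
\begin{itemize}
\item The variable $z[s]$ receives the concatenation of $h(c_0(s)),\dots,h(c_{L-1}(s))$.
\item The variable $w[j,s_{-j},x]$ receives $h(x)$, followed by $h(c_{N(j)}(s))$, followed by zeros.
\end{itemize}
The second rule is well defined because $s_{-j}$ determines the view. By Definition~\ref{def:template}, $\Phi(h)$ satisfies the atom~\eqref{eq:atom} whenever $h$ satisfies the $L$ constraints $(c_j(s),Q_j(s))$. This proves the first item.

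For the second item, let $g$ be any assignment in $B$ and choose a seed $s$ uniformly at random. Fix $j$ and condition on $s_{-j}=u$. The map $x\mapsto g(w[j,u,x])$ is now a fixed assignment to $X$, while $(s_j,\dots,s_{j+a-1})$ is still uniform in $[M]^a$. So this assignment satisfies $(c_j(s),Q_j(s))$ with probability at most $2/(3L)$. By the union bound over the $L$ players, $g$ satisfies the atom~\eqref{eq:atom} in $\rel B$ with probability at most $2/3$. In particular, $g$ violates some atom.

For the third item, let $\pE$ be a pseudo-solution of level $d$ for $I$, and define $\pE'f=\pE(f\circ\Phi)$. The value that $\Phi(h)$ gives to a variable of $\phi_I$ is read from at most $Lq$ values of $h$. So $\pE'$ is defined at level $\lfloor d/(Lq)\rfloor$, and it inherits (P1) and (P2).

To check (P3), let $f$ and $S$ be as in that condition, and let $T\subseteq X$ consist of the elements read for the variables in $S$. Then $|T|\le2d$, and $f\circ\Phi$ depends only on $T$. If the atom~\eqref{eq:atom} has its variables in $S$, then $z[s]\in S$, so all scopes $c_j(s)$ lie in $T$. Hence, whenever $h$ satisfies the constraints of $I$ within $T$, the assignment $\Phi(h)$ satisfies the atoms within $S$, and $f(\Phi(h))=0$. By (P3) for $\pE$, we conclude that $\pE'f=0$.
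\end{proof}

\subsection{Summary and consequences}

\begin{theorem} \label{thm:main}
For every rational $\alpha\in(0,1/2]$ there is a template $\AB$ of finite structures with the following properties.
\begin{enumerate}
\item \ea-$\PMC\AB$ is $\NP$-complete.
\item \ea-$\PMC\AB$ is solvable in time $2^{O(n^\alpha)}$.
\item Under ETH, there is a constant $C$ such that \ea-$\PMC\AB$ is not solvable in time $2^{n^\alpha/(\log n)^C}$, even on sentences with at most $n$ atoms.
\item The width and the Lasserre level of $\AB$ are both $\Theta(n^\alpha)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\alpha=a/L$, so that $L\ge2a$. Take $q$ from Lemma~\ref{lem:amplify}, and let $\AB$ be the guessing template with parameters $a,L,q$. Theorem~\ref{thm:upper} gives the second item and the upper bounds in the fourth.

Compose Theorem~\ref{thm:pcp}, Lemma~\ref{lem:amplify}, and Proposition~\ref{prop:reduction}. This maps a 3-CNF formula with $m$ clauses, in polynomial time, to a sentence with $n$ variables and at most $n$ atoms, where $n^\alpha\le m(\log m)^{O(1)}$. Satisfiable formulas are mapped to sentences true in $\rel A$, and unsatisfiable ones to sentences false in $\rel B$. This proves the first item. For large enough $C$, an algorithm as in the third item would decide satisfiability in time $2^{o(m)}$, which ETH excludes.

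For the remaining lower bound, let $n$ be large. Take the system from Theorem~\ref{thm:xor} with $m=\lfloor\varepsilon n^\alpha\rfloor$ equations. Its value is at most $3/4\le1-\delta$. Apply Lemma~\ref{lem:amplify} and then Proposition~\ref{prop:reduction}. If the constant $\varepsilon>0$ is small enough, the resulting sentence has at most $n$ variables. We pad it to exactly $n$ with variables that occur in no atom and are fixed to a constant in the pseudo-solution. The sentence is false in $\rel B$ and has a pseudo-solution of level $\Omega(n^\alpha)$ in $\rel A$. So the Lasserre level, and with it the width, is $\Omega(n^\alpha)$.
\end{proof}

Intermediate width does not require $\NP$-hardness.

\begin{corollary} \label{cor:affine}
For every rational $\alpha\in(0,1/2]$ there is a finite template whose Promise CSP is in $\Ptime$ and whose width and Lasserre level are $\Theta(n^\alpha)$.
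\end{corollary}

\begin{proof}
In the template of Theorem~\ref{thm:main}, keep only the symbols $R_Q$ in which every $Q_j$ is an affine subspace of $\{0,1\}^q$. The proof of the fourth item remains valid, because its lower bound uses only these symbols. Now $I(\phi)$ is a system of linear equations modulo $2$, and by Lemma~\ref{lem:game} it is correct to accept exactly when this system is solvable.
\end{proof}

In~\cite{ABB22}, a single family of hard problems accounts for all hardness in the fragment \eao. For the fragment \ea, no problem can account for all hardness unless the degree of the reductions is allowed to grow with the template.

\begin{corollary} \label{cor:blowup}
Assume ETH. For every $\NP$-hard problem $\Pi$ and every $d\geq 1$, there is a finite template $\AB$ such that \ea-$\PMC\AB$ is $\NP$-complete, but no polynomial-time reduction from $\Pi$ to it maps inputs of size $N$ to sentences with $O(N^d)$ variables.
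\end{corollary}

\begin{proof}
Some polynomial-time reduction maps 3-CNF formulas with $m$ clauses to instances of $\Pi$ of size $O(m^e)$, for a constant $e\ge1$. Apply Theorem~\ref{thm:main} with $\alpha<1/(de)$. A reduction as in the statement would decide satisfiability in time $2^{O(m^{de\alpha})}=2^{o(m)}$.
\end{proof}

The same time bounds hold for the other conjunctive fragment of~\cite{ABB22}, the quantified Promise CSP.

\begin{corollary}
The template $\AB$ of Theorem~\ref{thm:main} is also a template for the fragment \efa, and the first three items of that theorem hold for \efa-$\PMC\AB$.
\end{corollary}

\begin{proof}
The first-bit homomorphism is surjective, so every \efa-sentence true in $\rel A$ is true in $\rel B$~\cite{ABB22}. Every argument of a tuple in $R_Q^{\rel A}$ contains, at a fixed position, a block that must lie in some proper subset $Q_j$. For the arguments $w_{j,i}$ this uses $\ell\ge1$. Hence a sentence in which a universally quantified variable occurs in an atom is false in $\rel A$ and can be rejected. In any other sentence the universal quantifiers can be deleted.
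\end{proof}

\section{Conclusion}

Every rational number in $(0,1/2]$ is the exponent of a fixed finite promise template, both for running time and for width. A classification of Promise CSPs must therefore account for $\NP$-complete problems that are, under ETH, far easier than any $\NP$-complete CSP.

Three questions are left open. First, we know of no template with an exponent strictly between $1/2$ and $1$. Second, our weak structures are Boolean but the strong ones are large, and it is unclear whether subexponential $\NP$-complete problems exist when both structures are Boolean. Third, the exponent is positive for each of our templates. Is there a template whose width is unbounded but $n^{o(1)}$? Under ETH, its Promise CSP would not be $\NP$-hard, so it would either lie in $\Ptime$ or refute the dichotomy for Promise CSPs.

\end{document}
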